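\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{exe}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}

\title{Long-range intersections of independent self-avoiding walks\\ in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In five or more dimensions, two independent self-avoiding walks started at the origin meet only near the origin, and the number $c_n$ of $n$-step walks is of exact order $\mu^n$. Both properties are expected to fail in low dimensions. We prove that the first fails on $\Z^2$ and on $\Z^3$: the time of the last intersection of two independent uniform $n$-step walks is not tight. We also prove that the second fails on these lattices unless the walk spontaneously breaks its symmetry under reversal. In particular, $c_n/\mu^n$ is unbounded if the frequencies of local patterns obey a law of large numbers. The main step shows that a self-avoiding walk with bounded $c_n/\mu^n$ and without long-range intersections has diameter at most $n^{1/2+o(1)}$. Neither the existence of critical exponents nor any regularity of $c_n$ is assumed.

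\medskip\noindent
\textbf{Keywords:} absolute regularity; bubble diagram; connective constant; intersections of paths; mean-field behaviour; self-avoiding walk
\end{abstract}

\section{Introduction}

The self-avoiding walk is the basic lattice model of a linear polymer in a good solvent; see Madras and Slade \cite{MS}. Let $c_n$ be the number of $n$-step nearest-neighbour self-avoiding walks on $\Z^d$ from the origin, let $\PP_n$ be the uniform law on these walks, and let $\mu=\lim c_n^{1/n}$. It is predicted that $c_n\approx n^{\gamma-1}\mu^n$, with $\gamma=43/32$ for $d=2$ (Nienhuis \cite{Nie}) and $\gamma\approx1.157$ for $d=3$ (Clisby \cite{Cli}). Hara and Slade \cite{HS} proved $c_n\sim A\mu^n$ for $d\ge5$, and Bauerschmidt et al.\ \cite{BBS} obtained the logarithmic correction to the susceptibility of a weakly self-avoiding walk for $d=4$.

Much less is known on $\Z^2$ and $\Z^3$. Upper bounds on $c_n/\mu^n$ go back to Hammersley and Welsh \cite{HW}. For improvements see, e.g., Hutchcroft \cite{Hut}, Duminil-Copin et al.\ \cite{DGaHM} and Lu \cite{Lu}. Duminil-Copin and Hammond \cite{DH} showed that the walk is sub-ballistic, and Duminil-Copin et al.\ \cite{DGlHM} that its endpoint is delocalized. In the other direction, we know of no published lower bound of larger order than the submultiplicative one, $c_n\ge\mu^n$.

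The predicted difference between high and low dimensions comes from intersections. Let $X$ and $Y$ be independent walks with law $\PP_n$, and let
\[
L_n=\max\{i\vee j:\ X_i=Y_j\}
\]
be the time of their last intersection. Reading $X$ backwards and then $Y$ forwards shows that $\PP(L_n=0)=c_{2n}/c_n^2$, which should decay like $n^{1-\gamma}$; see Lawler et al.\ \cite{LSW}. Two cases are understood.

\begin{exe}
For simple random walks in place of $X$ and $Y$, the sequence $(L_n)$ is tight if and only if $d\ge5$. See Erd\H{o}s and Taylor \cite{ET} and Lawler \cite{Law}. The proof uses the Markov property and the fact that $n$ steps cover a distance of order $n^{1/2}$.
\end{exe}

\begin{exe}
For self-avoiding walks with $d\ge5$, the critical bubble diagram is finite \cite{HS}. It follows that $(L_n)$ is tight (see Section~\ref{sec:cons}). Two long polymers therefore do not feel each other beyond a bounded distance from a common end.
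\end{exe}

On $\Z^3$, two paths of $n$ steps and diameter $R$ can be expected to meet only if $R^3\lesssim n^2$. No bound near $R\lesssim n^{2/3}$ is known for the self-avoiding walk, and there is no Markov property. To our knowledge it has therefore been open whether independent self-avoiding walks have long-range intersections at all. Our first theorem shows that they do.

\begin{thm}\label{thm1}
Let $d\in\{2,3\}$. There is $c>0$ such that, for every $m$,
\[
\limsup_{n\to\infty}\PP(L_n>m)\ge c .
\]
\end{thm}

The second theorem concerns $c_n$ itself. We identify a walk with its word of steps. The reverse of $\zeta=(\zeta_1,\dots,\zeta_k)$ is $\check\zeta=(-\zeta_k,\dots,-\zeta_1)$, that is, the same path traversed backwards. Let $\#(\zeta,\omega)$ be the number of occurrences of $\zeta$ in $\omega$, and consider the condition
\begin{equation}\tag{R}
\frac{\#(\zeta,\omega)-\#(\check\zeta,\omega)}{n}\longrightarrow0\quad\text{in $\PP_n$-probability, for every word $\zeta$.}
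\end{equation}
The two counts have the same mean. Thus (R) holds whenever pattern frequencies concentrate around their means. It fails only if, with non-vanishing probability, the direction in which a long walk is traversed leaves an extensive trace in its local statistics.

\begin{thm}\label{thm2}
Let $d\in\{2,3\}$ and assume {\rm(R)}. Then $\sup_n c_n/\mu^n=\infty$, and Theorem~\ref{thm1} holds with $c=1$. In particular $\liminf_n c_{2n}/c_n^2=0$.
\end{thm}

Theorem~\ref{thm1} is unconditional. Theorem~\ref{thm2} falls short of the prediction $\gamma>1$ in two respects: we have not proved (R), and we obtain no rate of growth.

Both theorems are proved by contradiction. If $c_n/\mu^n$ is bounded, the walk seen from a typical time is a mixture of stationary processes, which we call phases, that are mixing up to a period. If independent copies of a phase do not meet at long range, a restricted bubble diagram converges, and this forces a diameter of at least $n^{2/d}$. Mixing suggests instead a diameter $n^{1/2}$. The difficulty is that a phase describes windows of fixed length only, while the diameter could be produced by rare stretches which no such window detects. The central step, Lemma~\ref{lem:transfer}, shows that a time whose past is typical on a large fixed scale has, with high probability, a past that is typical up to a scale comparable with $n$.

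Several ingredients are classical. The local surgery in Lemma~\ref{lem:contact} is of the kind used in Kesten's pattern theorem \cite{Kes}, \cite[Chapter 7]{MS}. Lemma~\ref{lem:bubble} adapts the last-intersection decomposition for random walks \cite{Law}. The upper Gibbs bound on limits of uniform measures is obtained as in Bowen \cite{Bow}, and the block estimate in Lemma~\ref{lem:phase} is standard for mixing sequences.

Section~\ref{sec:proof} contains the proofs. Section~\ref{sec:cons} derives consequences for the bubble diagram and the susceptibility, and Section~\ref{sec:disc} comments on what remains open.

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{sec:proof}

Let $d\ge2$, and let $|\cdot|$ be the supremum norm on $\Z^d$. Words are finite sequences of steps $\pm e_1,\dots,\pm e_d$, and $|\zeta|$ is the length of $\zeta$. A two-sided sequence of steps $\xi=(\xi_i)_{i\in\Z}$ has a \emph{past} $\xi^-=(\xi_i)_{i\le0}$ and a \emph{future} $\xi^+=(\xi_i)_{i\ge1}$. We write $\pi$ for a generic past, $\eta$ for a generic future, $T$ for the left shift, and $\xi(s,t]=(\xi_{s+1},\dots,\xi_t)$. Juxtaposition denotes concatenation.

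Each of these objects defines a path by $X_0=0$ and $X_t-X_{t-1}=\xi_t$. Its vertex set is $\ran(\cdot)$. For a word $\zeta$, the endpoint is $X(\zeta)$ and the diameter is $\Delta(\zeta)$. A \emph{dyadic} number is an element of $\{1,2,4,\dots\}$.

Let $W_n$ be the set of self-avoiding words of length $n$. Put $w(\zeta)=\mu^{-|\zeta|}$ if $\zeta$ is self-avoiding and $w(\zeta)=0$ otherwise, and regard $w$ as a measure on words. Then $w(\alpha\zeta)\le w(\alpha)w(\zeta)$ and $w(W_n)\ge1$. In Sections~\ref{sec:phases}--\ref{sec:diff} we assume
\begin{equation}\tag{H}
C:=\sup_{n\ge0} w(W_n)=\sup_{n\ge0} c_n/\mu^n<\infty .
\end{equation}
Then $\PP_n\le w\le C\,\PP_n$ on $W_n$. Cutting a word at times $s$ and $t$ gives
\begin{equation}\label{eq:window}
w\{\omega\in W_n:\ \omega(s,t]\in A\}\le C^2w(A),\qquad A\subset W_{t-s},\quad 0\le s<t\le n .
\end{equation}
We also set $M(n)^2=\sum_{\omega\in W_n}w(\omega)\Delta(\omega)^2$.

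We use two published results.
\begin{itemize}
\item[(A)] (Duminil-Copin and Hammond \cite[Theorem 1.1]{DH}.) For $d\ge2$ and $v>0$, the probability $\PP_n(\max_t|X_t|\ge vn)$ tends to zero.
\item[(B)] (Berbee \cite{Ber}; see also Bradley \cite[Section 4]{Bra}.) Let $\nu$ be the law of a stationary ergodic sequence whose absolute regularity coefficients are not all equal to one. Then there is $p\ge1$ such that $\nu$ is the average of the $p$ shifts $\nu_0,\dots,\nu_{p-1}$ of a $T^p$-invariant law, and under each $\nu_r$ the sequence of consecutive $p$-blocks is absolutely regular.
\end{itemize}

\subsection{Phases}\label{sec:phases}

For a stationary law $\nu$ of $\xi$, write $\nu(\zeta)$ for the probability that $\xi(0,|\zeta|]=\zeta$, and $\nu^\pm$ for the laws of $\xi^\pm$. Call $\nu$ \emph{dominated} if there is $B<\infty$ such that $\nu(\zeta)\le Bw(\zeta)$ for all words. The path of a dominated law is almost surely self-avoiding. A \emph{phase} is an ergodic dominated law.

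Given any sequence of lengths $N\to\infty$, the limits
\begin{equation}\label{eq:limit}
\lambda(\zeta)=\lim N^{-1}\,\E_N\,\#(\zeta,\omega)
\end{equation}
exist for all $\zeta$ along a subsequence. They define a stationary law $\lambda$, which is dominated by \eqref{eq:window}.

\begin{lem}\label{lem:phase}
Every dominated law is a countable mixture of phases. If $\nu$ is a phase, then:
\begin{itemize}
\item[(i)] $\nu\ll\nu^-\otimes\nu^+$;
\item[(ii)] there are $p\ge1$, $A<\infty$ and numbers $\beta(g)\to0$ such that, for all positive multiples $k,g$ of $p$, all $K\ge1$ and all $x>0$,
\[
\nu\big(\Delta(\xi(0,Kk])>4x+2Kg\big)\le AK\,M(k)^2/x^2+K\beta(g).
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $\nu$ be dominated. The entropy $H_k$ of $\xi(0,k]$ satisfies
\[
k\log\mu-\log B\le H_k\le\log c_k\le k\log\mu+\log C .
\]
The mutual information of $\xi^-$ and $\xi^+$ equals $\sup_k(2H_k-H_{2k})$, so it is at most $\log(BC^2)$. This gives (i).

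An invariant event agrees almost surely with an event of the past, and also with an event of the future. Hence every finite partition into invariant events has entropy at most $\log(BC^2)$. The invariant $\sigma$-field is therefore purely atomic, and conditioning on its atoms yields phases.

Now let $\nu$ be a phase. By (A) and domination, $X_n/n\to0$ in probability, so $\E_\nu\xi_1=0$. By (i), result (B) applies, and $\E_{\nu_r}X_p=p\,\E_\nu\xi_1=0$ for each $r$. Let $\beta(g)$ be the largest of the absolute regularity coefficients of the $\nu_r$ for a gap of $g$ steps.

Starting at time $0$, take $K$ blocks of length $k$ separated by gaps of length $g$. Under $\nu_r$ their joint law is within $K\beta(g)$ in total variation of that of independent blocks. Each block has centred displacement, and mean squared diameter at most $pBM(k)^2$. Suppose that all block diameters and all partial sums of block displacements are at most $x$ in norm. Then the whole stretch has diameter at most $4x+2Kg$. The inequalities of Chebyshev and Kolmogorov now give (ii), with $A=(d+1)pB$.
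\end{proof}

The next lemma says that the total weight of all ways of starting a walk which continues as a given phase is finite.

\begin{lem}\label{lem:Q}
Let $\nu$ be a phase. There is a finite measure $Q$ on self-avoiding futures such that $Q\ge Q_k$ for every $k\ge0$, where
\[
Q_k(E)=\sum_{\alpha\in W_k}w(\alpha)\,\nu^+\{\eta:\ \alpha\eta\text{ is self-avoiding and belongs to }E\}.
\]
\end{lem}

\begin{proof}
Let $[\zeta]$ be the set of futures beginning with $\zeta$. Then $Q_k[\zeta]\le Bw(\zeta)$ whenever $|\zeta|\ge k$. Fix $K$ and let $S=Q_0+\dots+Q_K$. Along the prefixes $\zeta$ of $S$-almost every future, the bounded martingale $Q_k[\zeta]/S[\zeta]$ converges to $dQ_k/dS$. The least upper bound of $Q_0,\dots,Q_K$ has density $\max_kdQ_k/dS$ with respect to $S$. Its mass is therefore
\[
\lim_{n\to\infty}\sum_{\zeta\in W_n}\max_{k\le K}Q_k[\zeta]\le BC .
\]
These least upper bounds increase with $K$. Let $Q$ be their limit.
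\end{proof}

\subsection{Transparency}

Let $f:\{0,1,\dots\}\to\N$ be nondecreasing. A time $t$ of a finite or infinite path is \emph{$f$-regular} if
\[
|s-t|\le f(|X_s-X_t|)\quad\text{for all times $s$ of that path.}
\]
A regular time of a path is regular for each subpath containing it. A self-avoiding path spends a finite time in each ball. Hence, under a phase, time $0$ is $f$-regular with probability as close to one as we wish, for a suitable $f$.

For a future $\eta$, a set $O\subset\Z^d$ and an integer $D\ge0$, let $N^f_D(\eta,O)$ be the number of $f$-regular times of $\eta$ at which its path is within distance $D$ of $O$. Call a phase \emph{transparent} if, for every $f$,
\[
N^f_0(\eta,\ran\eta')<\infty\qquad\text{for }\nu^+\otimes\nu^+\text{-almost every }(\eta,\eta').
\]
The corresponding property for a future and an independent past always holds.

\begin{lem}\label{lem:contact}
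Let $\nu$ be a phase and fix $f$. For $\nu^-\otimes\nu^+$-almost every $(\pi,\eta)$, we have $N^f_D(\eta,\ran\pi)<\infty$ for all $D$. In particular, $\nu$ is transparent if $\nu(\zeta)=\nu(\check\zeta)$ for all $\zeta$.
\end{lem}

\begin{proof}
Fix $O$ and $D$. Let $\omega\in W_n$ avoid $O$, and let $0<t<n$ be a regular time of $\omega$ with $|X_t-o|\le D$ for some $o\in O$. Let $\Lambda$ be the cube of radius $D+1$ around $o$, and let $a$ and $b$ be the first and last times at which $\omega$ is in $\Lambda$. Since $X_{t-1},X_{t+1}\in\Lambda$, regularity gives
\[
t-f(2D+1)\le a<t<b\le t+f(2D+1).
\]
The graph $\Lambda$ is $2$-connected, so it contains a self-avoiding path from $X_a$ to $X_b$ through $o$. Replace $\omega(a,b]$ by such a path. The new word $\omega'$ is self-avoiding, and its length differs from $n$ by an amount bounded in terms of $d$, $D$ and $f$.

The first visit of $\omega'$ to $O$ occurs within $|\Lambda|$ steps of time $a$. Thus $\omega'$ determines $a$, the inserted path, the deleted word and $t$, up to a bounded number of choices. By (H), the sum of $w(\omega)$ over all such pairs $(\omega,t)$ is bounded uniformly in $n$. Using domination and letting $n\to\infty$, we find that $N^f_D(\eta,O)<\infty$ for $\nu^+$-almost every $\eta$ which avoids $O$.

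Let $E$ be the event that $N^f_D(\eta,\ran\pi)<\infty$ for all $D$. Taking $O=\ran\pi\setminus\{0\}$, we see that $E$ holds almost surely on the event that $\pi\eta$ is self-avoiding. By Lemma~\ref{lem:phase}(i), $E$ has positive $\nu^-\otimes\nu^+$-probability.

Realize $\pi$ and $\eta$ as the past of $\xi$ and the future of $\xi'$, where $\xi$ and $\xi'$ are independent with law $\nu$. Shifting either sequence moves one path relative to the other by a unit vector, and adds or removes one vertex. So $E$ is invariant under $T\times\mathrm{id}$. Also, if $t\ge1$ is regular for $\eta$, then $t-1$ is regular for $T\eta$. Hence $(\mathrm{id}\times T)^{-1}E\subset E$, and these two sets have the same measure. Ergodicity of $\nu$, applied in each coordinate, shows that $E$ has probability one.

Finally, if $\nu(\zeta)=\nu(\check\zeta)$ for all $\zeta$, then $\ran\xi^-$ and $\ran\xi^+$ have the same law. The case $D=0$ then gives transparency.
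\end{proof}

For a phase $\nu$ and a past $\pi$, let
\[
e(\pi)=\nu^+\{\eta:\ \pi\eta\text{ is self-avoiding}\}.
\]
By Lemma~\ref{lem:phase}(i), $e>0$ holds $\nu^-$-almost surely.

\begin{lem}\label{lem:bubble}
Let $\nu$ be a transparent phase and let $\varepsilon>0$. There is a set $\cP^0$ of pasts with $\nu^-(\cP^0)\ge1-\varepsilon$ and $\inf_{\cP^0}e>0$, with the following property. If $\cN$ is the set of finite suffixes of elements of $\cP^0$, then
\[
G(x)=w\{\alpha\in\cN:\ X(\alpha)=x\}\qquad\text{satisfies}\qquad\sum_xG(x)^2<\infty .
\]
\end{lem}

\begin{proof}
Choose $c>0$ with $\nu^-(e<c)\le\varepsilon/3$. Choose $f$ such that time $0$ fails to be regular for $\xi$ with probability at most $\min(\varepsilon/3,c/4)$, and write $N=N_0^f$. By transparency and Lemma~\ref{lem:contact}, there is an integer $J$ such that
\[
\nu^+\otimes\nu^+\{N(\eta,\ran\eta')>J\}\le c^2/4,
\]
and such that
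\begin{equation}\label{eq:pastgood}
\nu^+\{\eta:\ N(\eta,\ran\pi)>J\}\le c/4
\end{equation}
for all $\pi$ outside a set of $\nu^-$-measure at most $\varepsilon/3$. Let $\cP^0$ consist of the pasts which satisfy \eqref{eq:pastgood}, have $e(\pi)\ge c$, and for which time $0$ is regular.

For self-avoiding futures $\omega$ and $\omega'$, let $\mathcal I(\omega,\omega')$ be the set of pairs $(i,j)$ such that $X_i(\omega)=X_j(\omega')$, the time $i$ is regular for $\omega$, and at most $2J$ regular times $t\ge i$ of $\omega$ satisfy $X_t(\omega)\in\ran\omega'$. Since $i$ determines $j$, we have $|\mathcal I(\omega,\omega')|\le2J$.

Let $\alpha$ and $\alpha'$ be suffixes of $\pi,\pi'\in\cP^0$ with $X(\alpha)=X(\alpha')$. Let $\eta,\eta'$ be independent with law $\nu^+$. With probability at least
\[
(c-c/4-c/4)\,c-c^2/4=c^2/4,
\]
all of the following hold: $\alpha\eta$ and $\alpha'\eta'$ are self-avoiding; time $0$ is regular for $\eta$; $N(\eta,\ran\pi')\le J$; and $N(\eta,\ran\eta')\le J$. On this event $(|\alpha|,|\alpha'|)\in\mathcal I(\alpha\eta,\alpha'\eta')$. Summing over $\alpha$ and $\alpha'$, and using Lemma~\ref{lem:Q},
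\[
\frac{c^2}4\sum_xG(x)^2\le\sum_{i,j}Q_i\otimes Q_j\{(i,j)\in\mathcal I\}\le\iint|\mathcal I|\,dQ\,dQ<\infty .\qedhere
\]
\end{proof}

\subsection{From fixed windows to macroscopic windows}

For a set $\cP$ of pasts, let $\cP_\ell$ be the set of suffixes of length $\ell$ of its elements.

\begin{lem}\label{lem:transfer}
Let $\nu$ be a transparent phase and let $\varepsilon>0$. There is a set $\cP^*$ of pasts with $\nu^-(\cP^*)\ge1-\varepsilon$ such that, for every $\cP\subset\cP^*$,
\[
\lim_{\ell_0\to\infty}\ \sup\ \PP_n\big(\omega(t-\ell_0,t]\in\cP_{\ell_0},\ \ \omega(t-\ell_1,t]\notin\cP_{\ell_1}\big)=0 .
\]
Here $\ell_0$ is dyadic, and the supremum is over dyadic $\ell_1>\ell_0$ and all $t,n$ with $2\ell_1\le t\le n$.
\end{lem}

\begin{proof}
We may assume $\varepsilon\le1/50$. Take $\cP^0$, $\cN$ and $G$ from Lemma~\ref{lem:bubble}, applied with $\varepsilon/2$, and let $c=\inf_{\cP^0}e$. Throughout the proof, $m$, $m'$ and $\ell$ are dyadic. Let $G_m$ be the contribution to $G$ of the words with length in $(m,2m]$, and let $\delta_m=\sum_xG_m(x)^2$. Lemma~\ref{lem:bubble} and the Cauchy--Schwarz inequality give
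\begin{equation}\label{eq:delta}
\sum_m\delta_m<\infty,\qquad \sup_x\,(G_m*G_m)(x)\le\delta_m .
\end{equation}

\emph{Step 1: spread words.} Say that a word or a future \emph{starts $m$-spread} if, for at least $m^2/2$ pairs $(u,v)\in(m,2m]^2$, it begins with $\alpha_1\alpha_2$, where $\alpha_1,\alpha_2\in\cN$, $|\alpha_1|=u$ and $|\alpha_2|=v$. Say that a word or a past \emph{ends $m$-spread} if, for at least $m^2/2$ such pairs, it ends with $\alpha_2\alpha_1$. These properties depend only on the first, respectively last, $4m$ steps.

Call $t$ good if the past of $T^t\xi$ belongs to $\cP^0$. Then $\xi(s,t]\in\cN$ for all $s<t$. By the ergodic theorem, almost surely, for all large $m$ at most $m/10$ times in $[-4m,4m]$ are not good. Hence almost every future starts $m$-spread for all large $m$, and almost every past in $\cP^0$ ends $m$-spread for all large $m$. Fix $m_0$ so large that
\[
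\cP^*=\{\pi\in\cP^0:\ \pi\text{ ends $m$-spread for all }m\ge m_0\}
\]
has measure at least $1-\varepsilon$.

A spread word is unlikely to visit a prescribed point. For $x\in\Z^d$ and $k\ge4m$,
\begin{equation}\label{eq:S1}
w\big\{\zeta\in W_k:\ \zeta\text{ ends $m$-spread},\ X_s-X_k=x\text{ for some }s\le k-4m\big\}\le\frac{2C^2k\,\delta_m}{m^2}.
\end{equation}
Indeed, each such $\zeta$ has at least $m^2/2$ factorizations $\zeta_0\rho\,\alpha_2\alpha_1$, with $\alpha_1,\alpha_2$ as above and $X(\rho)+X(\alpha_2)+X(\alpha_1)=-x$. The words $\rho$ of length less than $k$ have total weight at most $Ck$. Given $\rho$, the pairs $(\alpha_1,\alpha_2)$ have total weight at most $\delta_m$, by \eqref{eq:delta}. The length of $\zeta_0$ is then determined, so the sum over $\zeta_0$ contributes at most $C$.

The same argument, applied to factorizations $\eta(0,t]=\alpha_1\alpha_2\rho$ and combined with domination, gives
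\begin{equation}\label{eq:S2}
\nu^+\big\{\eta\text{ starts $m$-spread},\ X_t=x\text{ for some }t\in(4m,8m]\big\}\le\frac{16BC\,\delta_m}{m}.
\end{equation}

\emph{Step 2: reduction to a summability statement.} Fix $\cP\subset\cP^*$. Let $\cF_\ell$ be the set of words of length $2\ell$ which are not in $\cP_{2\ell}$, but whose last $\ell$ steps form a word of $\cP_\ell$. The events $\{\xi(-2\ell,0]\in\cF_\ell\}$ are disjoint, so
\begin{equation}\label{eq:disjoint}
\sum_\ell\nu(\cF_\ell)\le1 .
\end{equation}
Define
\[
b_\ell=\frac1{2\ell}\sum_{2\ell<k\le4\ell}w\{\zeta\in W_k:\ \zeta(k-2\ell,k]\in\cF_\ell\}.
\]
For $4\ell\le t\le n$, averaging \eqref{eq:window} over the windows $(t-k,t]$ gives
\[
\PP_n\big(\omega(t-2\ell,t]\in\cF_\ell\big)\le C^2b_\ell .
\]
The event in the lemma implies that $\omega(t-2\ell,t]\in\cF_\ell$ for some $\ell_0\le\ell\le\ell_1/2$. Its probability is thus at most $C^2\sum_{\ell\ge\ell_0}b_\ell$, and it suffices to prove
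\begin{equation}\label{eq:bsum}
\sum_\ell b_\ell<\infty .
\end{equation}

To do so, we attach a fresh future to each word counted in $b_\ell$. Put
\[
\Phi(\eta)=\sum_\ell\frac1{2\ell}\,\big|\{0\le t\le2\ell:\ \eta(t,t+2\ell]\in\cF_\ell\}\big| .
\]
By \eqref{eq:disjoint}, $\Phi$ is $\nu^+$-integrable. Choose $J$ and $m_1\ge m_0$ such that
\[
\cG=\{\eta:\ \Phi(\eta)\le J,\ \ \eta\text{ starts $m$-spread for all }m\ge m_1\}
\]
satisfies $\nu^+(\cG)\ge1-c/2$.

Let $\ell=4m$ with $m\ge m_1$. Let $\zeta\in W_k$ be counted in $b_\ell$, and let $\zeta'\in\cP_\ell$ be its last $\ell$ steps. The set of $\eta\in\cG$ for which $\zeta'\eta$ is self-avoiding has measure at least $c/2$. For each such $\eta$, one of the following holds:
\begin{itemize}
\item[(a)] $\zeta\eta$ is self-avoiding;
\item[(b)] $X_s(\zeta)-X_k(\zeta)=X_t(\eta)$ for some $s<k-\ell$ and some $t\ge1$.
\end{itemize}
Let $f_\ell$ and $h_\ell$ be the $w\otimes\nu^+$-measures of the pairs $(\zeta,\eta)$ of types (a) and (b), averaged over $2\ell<k\le4\ell$. Then
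\[
(c/2)\,b_\ell\le f_\ell+h_\ell .
\]

\emph{Step 3: pairs of type {\rm(b)}.} The word $\zeta$ ends $m$-spread, and $k\le16m$. For $t\le\ell$, fix $\eta$ and apply \eqref{eq:S1} to each of the $\ell$ points $X_t(\eta)$. For $t\in(4m',8m']$ with $m'\ge m$, fix $\zeta$ and apply \eqref{eq:S2} to each of the at most $k$ points $X_s(\zeta)-X_k(\zeta)$. With a constant $A$ depending only on $B$ and $C$, this gives
\[
h_{4m}\le A\sum_{m'\ge m}\frac m{m'}\,\delta_{m'} .
\]
By \eqref{eq:delta}, $\sum_\ell h_\ell<\infty$.

\emph{Step 4: pairs of type {\rm(a)}.} By Lemma~\ref{lem:Q}, $\sum_\ell f_\ell\le\int\Psi\,dQ$, where for a future $\omega$
\[
\Psi(\omega)=\sum_\ell\frac1{2\ell}\,\big|\{2\ell<k\le4\ell:\ \omega(k-2\ell,k]\in\cF_\ell,\ \ T^k\omega\in\cG\}\big| .
\]
We claim that $\Psi\le J+4$. If no shift of $\omega$ lies in $\cG$, then $\Psi(\omega)=0$. Otherwise, let $\tau\ge0$ be the first time with $T^\tau\omega\in\cG$. Only the scales $\ell\ge\tau/4$ contribute to $\Psi(\omega)$.

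At each such scale, at most $\tau$ values of $k$ satisfy $k-2\ell<\tau$. Together these contribute at most $\sum_{\ell\ge\tau/4}\tau/(2\ell)\le4$. For every other $k$, the word $\omega(k-2\ell,k]$ is the window $(t,t+2\ell]$ of $T^\tau\omega$, where $t=k-2\ell-\tau\in[0,2\ell]$. These values contribute at most $\Phi(T^\tau\omega)\le J$. This proves the claim.

Since $Q$ is finite, $\sum_\ell f_\ell<\infty$. Together with Step 3, this gives \eqref{eq:bsum}.
\end{proof}

\subsection{The diffusive bound}\label{sec:diff}

\begin{prop}\label{prop}
Let $d\ge2$. Assume {\rm(H)}, and assume that every phase is transparent. Then $M(n)=O(n^\sigma)$ for every $\sigma>1/2$, and $d\ge4$.
\end{prop}

\begin{proof}
Suppose that $M(n)/n^\sigma$ is unbounded. Taking its record times, we obtain $n_i\to\infty$ such that $M_i:=M(n_i)\to\infty$ and
\begin{equation}\label{eq:record}
M(k)\le(k/n_i)^\sigma M_i\qquad\text{for all }k\le n_i .
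\end{equation}

We first note that, for every phase $\nu$ and every sequence $\ell_i\le n_i$,
\begin{equation}\label{eq:slow}
\Delta(\xi(-\ell_i,0])/M_i\longrightarrow0\quad\text{in $\nu$-probability.}
\end{equation}
To see this, fix $K\ge2$ and $\theta>0$. Apply Lemma~\ref{lem:phase}(ii) with $x=\theta M_i$ and with $k$ a multiple of $p$ in $[n_i/K,2n_i/K]$. By \eqref{eq:record},
\[
\limsup_i\nu\big(\Delta(\xi(0,n_i])>5\theta M_i\big)\le A\,4^\sigma K^{1-2\sigma}\theta^{-2}+K\beta(g).
\]
Letting $g\to\infty$ and then $K\to\infty$ proves \eqref{eq:slow}.

Next we transfer this to the uniform walk. We claim that, for any $N_i\le n_i$ with $N_i\to\infty$,
\begin{equation}\label{eq:mean}
\E_{N_i}\Delta(\omega)=o(M_i).
\end{equation}
Suppose instead that $\E_{N_i}\Delta\ge\theta M_i$ along a subsequence, for some $\theta>0$. Fix $\kappa\in(0,1/3)$ with $2C(3\kappa)^\sigma<\theta$, and let $\ell_i$ be the dyadic number in $(\kappa N_i/2,\kappa N_i]$. Pass to a further subsequence along which the limit $\lambda$ in \eqref{eq:limit} exists. By Lemma~\ref{lem:phase}, $\lambda$ is a countable mixture of phases. Passing to a subsequence once more, we may assume that the convergence in \eqref{eq:slow} holds $\lambda$-almost surely.

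Fix $\varepsilon>0$, and choose finitely many phases $\nu^1,\dots,\nu^q$ of positive weight in $\lambda$, with total weight at least $1-\varepsilon$. By Lemma~\ref{lem:transfer} and Egorov's theorem, for each $r\le q$ there is a set $\cP^r$ of pasts with three properties: it has probability at least $1-\varepsilon$ under $\nu^r$; it satisfies the conclusion of Lemma~\ref{lem:transfer}; and the convergence in \eqref{eq:slow} is uniform on it.

Let $U_\ell=\bigcup_{r\le q}\cP^r_\ell$. Then $\lambda(U_\ell)\ge1-2\varepsilon$ for every $\ell$, and the words of $U_{\ell_i}$ have diameter $o(M_i)$ uniformly. Take $\ell_0$ so large that the $q$ suprema in Lemma~\ref{lem:transfer} sum to at most $\varepsilon$. Applying \eqref{eq:limit} to words of length $\ell_0$, we obtain
\[
\limsup_i\frac1{N_i}\sum_{t=2\ell_i}^{N_i}\PP_{N_i}\big(\omega(t-\ell_i,t]\notin U_{\ell_i}\big)\le3\varepsilon .
\]
By \eqref{eq:window} and \eqref{eq:record}, each window of length $\ell_i$ has mean squared diameter at most $C^2M_i^2$. We apply the Cauchy--Schwarz inequality to the windows outside $U_{\ell_i}$. As $\varepsilon$ is arbitrary, this gives
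\begin{equation}\label{eq:avg}
\frac1{N_i}\sum_{t=2\ell_i}^{N_i}\E_{N_i}\Delta\big(\omega(t-\ell_i,t]\big)=o(M_i).
\end{equation}

Write $N=N_i$ and $\ell=\ell_i$. Cover $\omega$ by consecutive windows of length $\ell$ and two end pieces, and average over the $\ell$ possible offsets. This yields
\[
\Delta(\omega)\le\Delta\big(\omega(0,3\ell]\big)+\Delta\big(\omega(N-\ell,N]\big)+\frac1\ell\sum_{t=2\ell}^{N}\Delta\big(\omega(t-\ell,t]\big).
\]
Since $N/\ell\le2/\kappa$, the bounds \eqref{eq:window}, \eqref{eq:record} and \eqref{eq:avg} give
\[
\E_{N_i}\Delta\le\big(2C(3\kappa)^\sigma+o(1)\big)M_i .
\]
This contradicts the choice of $\kappa$, and \eqref{eq:mean} follows.

Now fix $K$ with $C^2K^{1-2\sigma}<1$, and let $N_i=\lfloor n_i/K\rfloor$. Split $\omega\in W_{n_i}$ into $K$ blocks of length $N_i$, with diameters $\Delta_1,\dots,\Delta_K$, and a remainder of fewer than $K$ steps. Submultiplicativity of $w$, together with \eqref{eq:record} and \eqref{eq:mean}, gives
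\[
\sum_\omega w(\omega)\Delta_a^2\le C^2K^{-2\sigma}M_i^2,
\qquad
\sum_\omega w(\omega)\Delta_a\Delta_b\le C^3\big(C\,\E_{N_i}\Delta\big)^2=o(M_i^2)\quad(a\ne b).
\]
Since $\Delta(\omega)\le K+\sum_a\Delta_a$, we get $M_i^2\le(C^2K^{1-2\sigma}+o(1))M_i^2$. This is impossible, so $M(n)=O(n^\sigma)$.

It remains to show that $d\ge4$. Take $\sigma=3/5$ and any phase $\nu$; one exists by \eqref{eq:limit} and Lemma~\ref{lem:phase}. Let $\cN$ and $G$ be given by Lemma~\ref{lem:bubble} with $\varepsilon=1/4$. Stationarity gives $\nu(\xi(0,t]\in\cN)\ge3/4$ for all $t$. By domination and Chebyshev's inequality, there is $A$ such that $\nu(|X_t|>An^{3/5})\le1/4$ for all $t\le n$. Summing over $1\le t\le n$,
\[
\sum_{|x|\le An^{3/5}}G(x)\ge\frac n{2B}.
\]
By the Cauchy--Schwarz inequality, $\sum_xG(x)^2$ is at least a constant times $n^{2-3d/5}$ for every $n$. For $d\le3$ this contradicts Lemma~\ref{lem:bubble}.
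\end{proof}

\subsection{Conclusion}

We no longer assume (H).

\begin{lem}\label{lem:H}
If $\liminf_n\PP(L_n\le m)>0$ for some $m$, then {\rm(H)} holds.
\end{lem}

\begin{proof}
Given a pair $(X,Y)$ with $L_n\le m$, let $i$ be the last time at which $X$ lies on $Y$, say $X_i=Y_j$. Follow $X$ backwards from time $n$ to time $i$, and then $Y$ from time $j$ to time $n$. This is a self-avoiding path with between $2n-2m$ and $2n$ steps. Its first $2n-2m$ steps determine $(X,Y)$ up to a number of choices depending only on $m$ and $d$. Writing $r_n=c_n/\mu^n$, we obtain a constant $A$ such that
\[
r_n^2\le A\,r_{2n-2m}\qquad\text{for all large }n .
\]
Suppose that $r_n\ge2A$ for one such $n>2m$. Put $n_0=n$ and $n_{k+1}=2n_k-2m$. Then $n_k\to\infty$, $n_k\le2^kn$ and $r_{n_k}\ge A\,2^{2^k}$. This contradicts $r_n^{1/n}\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
The quantity $u_m=\limsup_n\PP(L_n>m)$ is nonincreasing in $m$. Suppose that it tends to zero. Then (H) holds by Lemma~\ref{lem:H}.

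Let $\nu$ be a phase. By domination, the probability that two independent futures meet at times $i,j$ with $m<i\vee j\le n$ is at most $(BC)^2\,\PP(L_n>m)$. Letting $n\to\infty$ and then $m\to\infty$, we see that the two futures almost surely meet only finitely often. So every phase is transparent, and Proposition~\ref{prop} gives $d\ge4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Suppose that (H) holds, and let $\nu$ be a phase. The law of $\xi(0,n]$ is at most $BC\,\PP_n$, so the convergence in (R) also holds in $\nu$-probability. The ergodic theorem then gives $\nu(\zeta)=\nu(\check\zeta)$ for all $\zeta$. By Lemma~\ref{lem:contact} every phase is transparent, and Proposition~\ref{prop} gives $d\ge4$, a contradiction.

Thus (H) fails. By Lemma~\ref{lem:H}, $\liminf_n\PP(L_n\le m)=0$ for every $m$. The case $m=0$ is the last assertion.
\end{proof}

\section{The bubble diagram and the susceptibility}\label{sec:cons}

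Let $z_c=1/\mu$. The susceptibility and the critical bubble diagram are
\[
\chi(z)=\sum_nc_nz^n,\qquad \mathsf B=\sum_x w\{\zeta:\ X(\zeta)=x\}^2 .
\]
One always has $\chi(z)\ge z_c/(z_c-z)$. If $\mathsf B<\infty$, a matching upper bound $\chi(z)=O((z_c-z)^{-1})$ holds; see \cite[Section 1.5]{MS}.

\begin{cor}
Let $d\in\{2,3\}$. Then $\mathsf B=\infty$. If {\rm(R)} holds, then also
\[
\limsup_{z\uparrow z_c}\,(z_c-z)\chi(z)=\infty .
\]
\end{cor}

\begin{proof}
Suppose that $(z_c-z)\chi(z)$ is bounded. Taking $z=z_ce^{-1/n}$ gives a constant $A$ with $\sum_{k\le n}r_k\le A(n+1)$ for all $n$. Hence $r_k+r_{n-k}\le2A$ for some $k\le n$, and $r_n\le r_kr_{n-k}\le A^2$. So (H) holds. The second assertion now follows from Theorem~\ref{thm2}.

If $\mathsf B<\infty$, then (H) holds by what we have just shown, and
\[
\PP(L_n>m)\le C^2\sum_{\substack{X(\zeta)=X(\zeta')\\ |\zeta|\vee|\zeta'|>m}}w(\zeta)w(\zeta').
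\]
The right side does not depend on $n$, and it is the tail of a convergent series. Thus $(L_n)$ is tight, which Theorem~\ref{thm1} excludes.
\end{proof}

Divergence of the bubble diagram is a first-moment statement, and it could in principle be caused by rare pairs of walks with many intersections. Theorem~\ref{thm1} says more: long-range intersections occur with non-vanishing probability.

\section{Discussion}\label{sec:disc}

On $\Z^2$ and $\Z^3$, independent self-avoiding walks interact at arbitrarily large scales, in contrast with $d\ge5$. The proof needs no a priori bound on the size of the walk beyond sub-ballisticity, because the absence of long-range intersections would itself imply a diffusive bound. The dimension enters only in the last lines of Proposition~\ref{prop}, through the inequality $1/2<2/d$. For $d=4$ the argument stops at $M(n)\le n^{1/2+o(1)}$, and a contradiction would require control of logarithmic factors.

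The proof also shows what remains to be excluded in order to drop (R) from Theorem~\ref{thm2}. If $c_n/\mu^n$ were bounded on $\Z^2$ or $\Z^3$, there would be a phase with zero drift and finite mutual information between past and future, which differs from its own reverse. Two independent futures of this phase would meet infinitely often with positive probability, while a future would avoid an independent past with positive probability. We do not expect such a phase to exist, but we have not ruled it out. Replacing the upper limits in our theorems by limits, and proving $c_n\ge n^{\varepsilon}\mu^n$, remain open as well.

\end{document}
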